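\documentclass[12pt]{amsart}
\usepackage{amssymb,times,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ru}{\mathrm{Ru}}

\begin{document}
\title[Non-minimality of vector fields transverse to contact structures]{On the non-minimality of vector fields transverse to contact structures in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gottschalk conjecture, minimal flow, contact structure, pseudo-holomorphic curve, Ruelle invariant}

\begin{abstract}
We prove Gottschalk's conjecture for vector fields that are transverse to a contact structure: on the $3$-sphere, such a vector field has an orbit that is not dense. No invariant volume is assumed. More generally, if a minimal vector field on a closed $3$-manifold is transverse to a contact structure, then the manifold is aspherical and the contact structure is universally tight. As an application, a uniquely ergodic volume-preserving flow on the $3$-sphere has zero Ruelle invariant.
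\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Reeb vector field on a closed $3$-manifold has two separate features: it is transverse to a contact structure, and it preserves a volume. Its dynamics is by now well explored. There is always a periodic orbit \cite{Ho,T1}, and pseudo-holomorphic curves project to surfaces transverse to the flow, which Colin, Dehornoy and Rechtman assemble, in the nondegenerate case, into a broken book decomposition \cite{CDR}. For an arbitrary vector field even periodic orbits may be missing, as shown by K.~Kuperberg's smooth examples on $\Sp^3$ \cite{K}. One basic question survives these examples. It was raised by Gottschalk in 1958 \cite{Go} and taken up by Smale \cite{Sm}: can all the orbits of a vector field on $\Sp^3$ be dense? \emph{Gottschalk's conjecture} is that they cannot.

We prove the conjecture for the vector fields that keep only the first of the two features.

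\begin{thm}\label{thm: sphere}
Every vector field on $\Sp^3$ that is transverse to a contact structure has an orbit that is not dense.
\end{thm}

All objects in this paper are $C^\infty$. A vector field is \emph{minimal} if all its orbits are dense. The contact structure in Theorem~\ref{thm: sphere} may be tight or overtwisted, and may induce either orientation. The hypothesis is open in the $C^0$-topology and says nothing about the derivatives of the vector field $X$ beyond the existence of one contact form $\alpha$ with $\alpha(X)>0$. Equivalently, $\langle X,\operatorname{curl}X\rangle$ vanishes nowhere for some Riemannian metric.

On a general manifold we obtain the following restrictions.

\begin{thm}\label{thm: main}
Let $X$ be a minimal vector field on a closed connected $3$-manifold $Y$. If $X$ is transverse to a contact structure $\xi$, then $Y$ is aspherical and $\xi$ is universally tight.
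\end{thm}

Minimal vector fields transverse to contact structures do exist. The linear vector field $a\partial_x+b\partial_y+\partial_z$ on the $3$-torus is transverse to the kernel of $dz+\epsilon(\cos z\,dx+\sin z\,dy)$ for small $\epsilon>0$. The horocycle flow of a closed hyperbolic surface, which is minimal \cite{Hed}, gives another example, by Section~\ref{ssec: tangent}.

The closest earlier work is that of Fish and Hofer \cite{FH}. They prove that no compact regular energy level in $\R^4$ is minimal. They prove the same for hypersurfaces in exact symplectic cobordisms whose positive end is a sphere, is overtwisted, or has nontrivial $\pi_2$. Much richer families of invariant sets were then found by Cristofaro-Gardiner and Prasad for Reeb flows \cite{CGP}, and by Prasad for energy levels in $\R^4$ \cite{P}. All these results concern volume-preserving flows, and the invariant volume supplies the energy on which their estimates rest. Theorems~\ref{thm: sphere} and~\ref{thm: main} apply to dissipative flows. They do not contain the theorem of Fish and Hofer, which has no transversality hypothesis.

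\medskip

The proof takes place in $\R\times Y$, with an almost complex structure for which the cylinders over the orbits of $X$ are holomorphic. The contact structure serves only to produce holomorphic curves of genus zero that go arbitrarily far down and meet each other at most once; these are Gromov's lines \cite{Gr} or Bishop's discs as used by Hofer \cite{Ho}. The final contradiction follows the intersection argument of \cite{FH}: a curve has a piece transverse to the orbit cylinders, and a much deeper curve, which fills up the cylinders of a minimal flow, has to meet this piece many times.

The new point is to carry this out with no energy bound, hence with no a priori local area bound far down. We replace the energy by two ingredients. The first is a localized Gauss--Bonnet formula, in the manner of Ilmanen \cite{I}. It shows that most of the area of a curve of genus zero lies in discs of definite size, however large this area is. This principle goes back to Ahlfors' theory of covering surfaces; compare de Th\'elin's laminarity theorem \cite{dT}. The second is dynamical. As in \cite{CDR} we project the curves to surfaces transverse to the flow, and we count their crossings with one long orbit. This bounds the number of discs that are uniformly transverse to the cylinders.

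\medskip

We give two applications. The first allows tangencies.

\begin{cor}\label{cor: tangent}
Let $\alpha$ be a contact form on a closed connected $3$-manifold that is not aspherical. No vector field $X$ with $\alpha(X)\ge0$ is minimal. In particular, a vector field on $\Sp^3$ is not minimal if it is tangent to a contact structure, or if it never makes an obtuse angle with the Hopf vector field.
\end{cor}

The last case may be compared with Seifert's theorem \cite{Se}, which gives a periodic orbit when the angle with the Hopf vector field is small.

The second application concerns the \emph{Ruelle invariant} \cite{R}, the mean speed at which the linearized flow turns around the orbits. Its definition is recalled in Section~\ref{ssec: ruelle}.

\begin{thm}\label{thm: ruelle}
A minimal vector field on $\Sp^3$ has an invariant probability measure with zero Ruelle invariant. In particular, a uniquely ergodic volume-preserving vector field on $\Sp^3$ has zero Ruelle invariant.
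\end{thm}

This is the counterpart of a theorem of Taubes \cite{T2}, by which such a vector field has zero helicity.

We do not prove Gottschalk's conjecture in full. By Theorem~\ref{thm: sphere}, it would follow from the next statement, which we leave open.

\begin{conj}\label{conj}
Every minimal vector field on a closed orientable $3$-manifold is transverse to a contact structure, positive or negative.
\end{conj}

Section~\ref{sec: setting} introduces descending sequences of holomorphic curves. In Section~\ref{sec: construction} we construct them from a transverse contact structure. In Section~\ref{sec: exclusion}, which is the core of the paper and makes no use of contact geometry, we show that a minimal vector field has none. The results above are deduced in Section~\ref{sec: applications}.

\section{Vector fields and descending sequences}\label{sec: setting}

\subsection{The cylinder over a flow}

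Let $X$ be a nowhere vanishing vector field on a closed connected orientable $3$-manifold $Y$, with flow $\phi^t$. Choose a $1$-form $\mu$ with $\mu(X)=1$, and a complex structure and a Hermitian metric on $\xi=\ker\mu$. Denote by $\tau$ and $\pi$ the projections of $\R\times Y$ to $\R$ and $Y$. Extend the complex structure to $\R\times Y$ by $J\partial_\tau=X$. Extend the metric so that $\partial_\tau$ and $X$ are orthonormal and orthogonal to $\xi$. Then $J$ is orthogonal, the metric is a product, and both are invariant under translations in $\tau$. The letter $c$ denotes positive constants that depend only on these data.

A \emph{curve} is an immersed $J$-holomorphic surface, with its induced metric and its complex orientation. We write $dA$ for its area form and $|E|$ for the area of a subset $E$. A curve is \emph{vertical} if it is tangent to the plane field $\langle\partial_\tau,X\rangle$. A connected vertical curve lies in the cylinder over an orbit, and is flat.

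Let $v=a\partial_\tau+bX+w$, with $w\in\xi$, be a unit vector tangent to a curve $C$. The number $h=|w|\in[0,1]$ depends only on the tangent plane. We call it the \emph{slope}. Evaluating forms on the pair $(v,Jv)$ gives, along $C$,
\begin{equation}\label{eq: basic}
d\tau\wedge\mu=(1-h^2)\,dA,\qquad |d\mu|\le c\,h\,dA,\qquad |\nabla\tau|^2=1-h^2,
\end{equation}
where $\nabla\tau$ is the gradient on $C$. The component of $\partial_\tau$ normal to $C$ has length $h$. The unit tangent vector $T=J\nabla\tau/|\nabla\tau|$ of a regular level curve of $\tau$ satisfies $|T-X|\le2h$.

Where $h>0$, the map $\pi|_C$ is an immersion transverse to $X$, and we orient $Y$ so that it is positively transverse. Since translations preserve $J$, the normal component of $\partial_\tau$ solves the linearized Cauchy--Riemann equation. By the similarity principle, the zeros of $h$ are therefore isolated on every connected curve that is not vertical. For this and the other basic facts on curves (elliptic estimates, monotonicity of area, positivity of intersections, adjunction, Gromov compactness) we refer to \cite{MS}.

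\subsection{Descending sequences}

\begin{defn}\label{defn: descending}
A \emph{descending sequence} is a sequence $(C_j)$ of embedded curves, each of which is a closed subset of $(-\infty,0)\times Y$, such that:
\begin{itemize}
\item[(D1)] $C_j$ has genus zero and no compact component;
\item[(D2)] $\beta_j=\min_{C_j}\tau$ is finite and tends to $-\infty$;
\item[(D3)] for every $t<0$, the areas $|C_j\cap\{\tau\ge t\}|$ are bounded;
\item[(D4)] for every closed $2$-form $\sigma$ on $Y$, the integrals $\int_{C_j}\pi^*\sigma$ are bounded;
\item[(D5)] two different terms of the sequence meet in at most one point.
\end{itemize}
\end{defn}

The bound in (D3) may grow arbitrarily fast as $t\to-\infty$. Condition (D4) is a homological normalization.

\begin{thm}\label{thm: none}
A minimal vector field has no descending sequence.
\end{thm}

\section{Construction of descending sequences from a contact structure}\label{sec: construction}

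In this section $X$ is transverse to a contact structure $\xi$. We take for $\mu$ the contact form of $\xi$ with $\mu(X)=1$, and on $\xi$ a complex structure compatible with $d\mu$, with the metric $d\mu(\cdot,J\cdot)$. We prove:

\begin{prop}\label{prop: exist}
There is a descending sequence if $Y=\Sp^3$, or if $\xi$ is overtwisted, or if $\pi_2(Y)\ne0$.
\end{prop}

Although $X$ need not be the Reeb vector field of $\mu$, the almost complex structure $J$ is tame. Indeed, for a unit vector $v=a\partial_\tau+bX+w$,
\[
d\mu(v,Jv)=|w|^2+b\,d\mu(X,Jw)+a\,d\mu(w,X)\ge \tfrac12h^2-c(1-h^2).
\]
For a large constant $\kappa$, the form $\Omega=d(e^{\kappa\tau}\mu)$ thus satisfies $\Omega(v,Jv)\ge\frac12e^{\kappa\tau}$. Note that $(\R\times Y,\Omega)$ is the symplectization of $(Y,\xi)$.

\subsection{Lines}

Assume that $Y=\Sp^3$ or that $\xi$ is overtwisted. We use two results. A tight contact structure on $\Sp^3$ is isomorphic to the standard one \cite{E2}. An overtwisted closed contact $3$-manifold is the concave end of a Stein cobordism whose convex end is any prescribed closed connected contact $3$-manifold \cite{EH}. In both cases we get a connected exact symplectic cobordism from $(Y,\xi)$ to the standard contact sphere, built with handles of index at most $2$.

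Attach the negative half of the symplectization to its concave end. Extend its convex end to a round sphere, and glue there the complement of a ball in $\C P^2$. After rescaling we obtain a connected symplectic manifold $(W,\Omega)$ that is the union of a compact set and of the end $((-\infty,0]\times Y,d(e^{\kappa\tau}\mu))$. It contains the line at infinity $L$, and it has the following properties.
\begin{itemize}
\item There is $a_0>0$ with $\int_A\Omega=a_0\,(A\cdot L)$ for all $A\in H_2(W)$. This holds in each of the two pieces glued along the sphere, hence in $W$ by the Mayer--Vietoris sequence.
\item The restriction $H^2(W;\R)\to H^2(Y;\R)$ is onto, since $W$ is built from its end without $3$-handles.
\end{itemize}
Extend $J$ to a tame almost complex structure on $W$ for which $L$ is holomorphic. Call \emph{line} a holomorphic sphere homologous to $L$.

Since $L\cdot L=1$ and $c_1(L)=3$, every line is embedded by the adjunction formula, and two distinct lines meet in exactly one point. By automatic transversality \cite{HLS}, the union of all lines is open in $W$. Suppose that this union is relatively compact. No bubbling can occur, because $a_0$ is the least positive symplectic area. So the union is compact, by Gromov's theorem. This is impossible, as it is nonempty and $W$ is connected and noncompact.

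There is thus a sequence of distinct lines on which $\min\tau$ tends to $-\infty$. Let $C_j$ be their intersections with $\{\tau<0\}$. Conditions (D1), (D2) and (D5) are clear, and (D3) follows from tameness. For (D4), extend $\pi^*\sigma$ to a closed form on $W$. Its integral is the same on all lines, and the part of a line outside $\{\tau<0\}$ has bounded area.

\subsection{Discs}

It remains to treat the case where $\xi$ is tight and $\pi_2(Y)\neq0$. By the sphere theorem and the elimination lemma \cite{E2}, there is an embedded sphere $S\subset Y$ that is not null-homotopic and whose characteristic foliation has exactly two singular points, both elliptic. Put $W=(-\infty,1]\times Y$ and view $S$ in $\partial W$. Keep $J$ on $\{\tau\le0\}$. Extend it to a tame structure which, near $\partial W$, is the one used in \cite{Ho}: the boundary is $J$-convex, and $(J,S)$ is standard near the two elliptic points. Since $\Omega$ is exact, $W$ contains no holomorphic sphere.

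In this situation the theory of filling by holomorphic discs \cite{Gr,E1,Ho,Y} gives the following. The Bishop family issued from one elliptic point extends to a one-parameter family of disjoint embedded holomorphic discs with boundary on $S$. Each disc, together with a subdisc of $S$, bounds the ball swept out by the preceding ones. If the family stays in a compact subset of $W$, then it sweeps out a ball bounded by $S$.

The last conclusion is excluded, since $S$ is not null-homotopic in $W$. So there are discs on which $\min\tau$ tends to $-\infty$; let $C_j$ be their intersections with $\{\tau<0\}$. The integral of a closed form over one of the discs equals its integral over a subdisc of $S$. Applied to $\Omega$ this gives (D3), and applied to $\pi^*\sigma$ it then gives (D4). The other conditions are clear. This proves Proposition~\ref{prop: exist}.\qed

\section{Minimal vector fields have no descending sequence}\label{sec: exclusion}

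We now prove Theorem~\ref{thm: none}. Throughout this section $X$ is minimal, so it has no periodic orbit, and $(C_j)$ is a descending sequence. We write $C$ for any of its terms, and set
\[
C[t,s]=C\cap\{|\tau-t|\le s\},\qquad C^-=C\cap\{\tau\le-8\}.
\]
By (D1), the curve $C_j$ meets every level between $\beta_j$ and $0$. By monotonicity of area,
\begin{equation}\label{eq: lower}
|C_j[t,1]|\ge c^{-1}\qquad\text{for }\beta_j\le t\le-2.
\end{equation}

\subsection{Curvature from the genus}

Denote by $\II$ the second fundamental form of $C$, by $K=K^+-K^-$ its Gauss curvature, and by $D(x,\rho)$ its intrinsic discs. Differentiating the $J$-invariance of the tangent plane shows that the mean curvature of a curve is bounded in terms of $\nabla J$. The Gauss equation then gives
\begin{equation}\label{eq: gauss}
\big|\,|\II|^2+2K\,\big|\le c .
\end{equation}
In particular $K\le c$.

We start with a consequence of the absence of periodic orbits.

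\begin{lemma}\label{lemma: loops}
For every $\ell\ge1$ there is $\eta>0$ with the following property. If $\gamma$ is a closed immersed curve in $Y$ of length at most $\ell$, with unit tangent $T$ and curvature vector $k$, then
\[
\int_\gamma(1+|k|)\,|T-X|\,ds\ge\eta .
\]
\end{lemma}

\begin{proof}
Put $e=|T-X|$, and suppose that the integral tends to zero along a sequence of such loops. By Fenchel's theorem, applied after an isometric embedding of $Y$ in a Euclidean space, $\int_\gamma(1+|k|)\ge c^{-1}$. Hence $\min e\to0$. Since $|(e^2)'|\le c(1+|k|)e$, we also have $\max e\to0$. The lengths do not tend to zero, because a loop in a flow box cannot be everywhere almost tangent to $X$. So a subsequence of the loops converges to a periodic orbit, a contradiction.
\end{proof}

The next estimate is the only place where the genus is used.

\begin{lemma}\label{lemma: GB}
For every $\ell\ge1$ there is a constant $c_\ell$ such that, for every smooth function $\psi$ with compact support in $(-\infty,0)$,
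\[
\Big|\int_C\psi(\tau)K\,dA\Big|\le\int_C|\psi'(\tau)|\Big(\frac{2\pi}{\ell}+c_\ell\,h\,(1+|\II|)\Big)dA .
\]
\end{lemma}

\begin{proof}
Let $t<0$ be a regular value of $\tau$ on $C$. Put $C_t=C\cap\{\tau\le t\}$ and $\Gamma_t=\partial C_t$, and let $b(t)$ be the number of circles in $\Gamma_t$. Every component of $C_t$ is compact and planar and has nonempty boundary, so $|\chi(C_t)|\le b(t)$.

The Hessian of $\tau$ on $\R\times Y$ vanishes, so its Hessian on $C$ is $\langle\II,\partial_\tau\rangle$. The geodesic curvature $k_g$ of $\Gamma_t$ in $C$ and its ambient curvature $k$ therefore satisfy
\[
|k_g|\le\frac{h\,|\II|}{|\nabla\tau|},\qquad |k|\le|\II|+|k_g|\le\frac{2|\II|}{|\nabla\tau|}.
\]
Count separately the circles of length greater than $\ell$ and the other ones. By Lemma~\ref{lemma: loops} and the inequality $|T-X|\le2h$,
\[
b(t)\le\int_{\Gamma_t}\Big(\frac1\ell+\frac{2}{\eta}\,h\,(1+|k|)\Big)ds .
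\]
Since $|\nabla\tau|\le1$, the Gauss--Bonnet formula gives
\[
\Big|\int_{C_t}K\,dA\Big|\le2\pi b(t)+\int_{\Gamma_t}|k_g|\,ds\le\int_{\Gamma_t}\Big(\frac{2\pi}\ell+c_\ell\,h\,(1+|\II|)\Big)\frac{ds}{|\nabla\tau|}.
\]
Finally $\int_C\psi(\tau)K\,dA=-\int\psi'(t)\big(\int_{C_t}K\,dA\big)dt$, and we conclude by the coarea formula.
\end{proof}

Apply the lemma with $\ell=1$ to the square of a cut-off function $\psi$. With \eqref{eq: gauss} this gives
\[
\int_C\psi^2|\II|^2\le c\int_C\psi^2+c\int_C|\psi\psi'|\,(1+|\II|).
\]
By the Cauchy--Schwarz inequality the last term can be absorbed, and we obtain
\begin{equation}\label{eq: total}
\int_{C[t,s]}\big(|\II|^2+K^-\big)\,dA\le c\,|C[t,s+1]|\qquad\text{if }t+s\le-2.
\end{equation}

\subsection{Regular points}

Let $\rho\le\rho_0$, where $\rho_0<1/4$ is a small constant. A point $x\in C$ with $\tau(x)\le-1$ is \emph{$\rho$-regular} if $|\II|\le1/\rho$ on $D(x,\rho)$. We then call $D(x,\rho/10)$ the \emph{plaque} at $x$. The disc $D(x,\rho)$ has area at most $c\rho^2$. The plaque is a graph over its tangent plane at $x$, and elliptic estimates bound all the derivatives of this graph in terms of $\rho$. So, for fixed $\rho$, every sequence of plaques has a subsequence that converges smoothly after translation in $\tau$.

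Part (a) of the next lemma is an $\epsilon$-regularity statement in the style of Choi and Schoen \cite{CS}.

\begin{lemma}\label{lemma: regular}
There are $\epsilon_0,\rho_0>0$ such that the following holds for all $\rho\le\rho_0$.
\begin{itemize}
\item[(a)] If $\tau(x)\le-1$ and $\int_{D(x,2\rho)}K^-\le\epsilon_0$, then $x$ is $\rho$-regular.
\item[(b)] If $t+s\le-2$, the points of $C[t,s]$ that are not $\rho$-regular form a set of area at most $c\rho^2\int_{C[t,s+1]}K^-$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Otherwise there are counterexamples with $\rho\to0$ and $\int_{D(x,2\rho)}K^-\to0$. Let $y$ maximize $(2\rho-d(x,y))|\II(y)|$ on $D(x,2\rho)$, and put $q=|\II(y)|$. The maximum is at least $1$. Hence $q\to\infty$, the disc $D(y,1/(2q))$ lies in $D(x,2\rho)$, and $|\II|\le2q$ on it. Dilate by $q$. Near $y$, a subsequence converges smoothly to a complex curve in $\C^2$ with $|\II|=1$ at the base point. Its Gauss curvature there is negative. This contradicts the scale invariance of $\int K^-$.

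(b) Let $x_1,\dots,x_N$ be a maximal $4\rho$-separated family among the points in question. The discs $D(x_i,2\rho)$ are disjoint, so $N\epsilon_0\le\int_{C[t,s+1]}K^-$ by (a). The set to be estimated lies in the $4\rho$-neighborhood $U$ of the $x_i$, and $U\subset C[t,s+1]$.

Up to a null set, $U$ is the disjoint union of geodesic rays issued from the $x_i$, each one stopped when it reaches length $4\rho$ or ceases to minimize the distance to $\{x_1,\dots,x_N\}$. On such a ray, of length $R$, the polar area density $G$ solves $G''=-KG$ with $G(0)=0$ and $G'(0)=1$. So $G(r)\le r\big(1+\int_0^RK^-G\big)$. Integrating over all the rays gives $|U|\le8\rho^2\big(2\pi N+\int_UK^-\big)$, and (b) follows.
\end{proof}

For $\epsilon\le\rho_0$, define the \emph{transverse part} of $C$ by
\[
P_\epsilon(C)=\{x\in C:\ \tau(x)\le-5,\ x\text{ is $\epsilon$-regular},\ h(x)\ge\epsilon\}.
\]
A point below level $-5$ lies in $P_\epsilon(C)$, or has slope less than $\epsilon$, or is not $\epsilon$-regular. Lemma~\ref{lemma: regular}(b) and \eqref{eq: total} thus give
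\begin{equation}\label{eq: slope}
\int_{C[t,1]}h^2\,dA\le c\,\epsilon^2\,|C[t,3]|+|P_\epsilon(C)\cap C[t,1]|\qquad\text{for }t\le-8.
\end{equation}

\subsection{Counting crossings with an orbit}

The following lemma plays the role of an energy bound.

\begin{lemma}\label{lemma: flux}
After passing to a subsequence of $(C_j)$, for every $\epsilon\le\rho_0$ the areas $|P_\epsilon(C_j)|$ are bounded independently of $j$.
\end{lemma}

\begin{proof}
\emph{Step 1: convergence in a thin slab.}
By (D3) and \eqref{eq: total}, the images under $\tau$ of the measures $K^-dA$ on $C_j[-3,1]$ have bounded mass. Extract a subsequence along which they converge, and choose $t_0\in(-7/2,-5/2)$ that is not an atom of the limit. For small $\delta>0$ and large $j$ we have $\int_{C_j[t_0,4\delta]}K^-\le\epsilon_0$. So all the points of $C_j[t_0,2\delta]$ are $\delta$-regular.

In the slab $\{|\tau-t_0|<2\delta\}$ the curves $C_j$ now have bounded area and bounded second fundamental form. A subsequence converges smoothly, as immersed surfaces, to a properly immersed curve $C_\infty$ of finite area. No component of $C_\infty$ is vertical, since a vertical component of finite area would lie over a periodic orbit. So the zeros of $h$ on $C_\infty$ are isolated. Choose an interval $[t_1,t_2]\subset(-4,-2)$ of regular values of $\tau|_{C_\infty}$ over which $h>0$. The part of $C_\infty$ over this interval is an immersion $u_\infty$ of a finite union $\Sigma$ of compact annuli. For large $j$, the part of $C_j$ over this interval is parametrized by a map $u_j$ on $\Sigma$ with $\tau\circ u_j=\tau\circ u_\infty$, and $u_j\to u_\infty$ smoothly.

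\smallskip
\emph{Step 2: transverse surfaces with a common boundary.}
Discard finitely many terms, so that all the $u_j$ are very close to $u_\infty$ in the $C^1$-topology. Interpolating, we find maps $u_j'$ that agree with $u_j$ near level $t_1$ and with $u_1$ near level $t_2$, and that are still $C^1$-close to $u_\infty$. Then $\pi\circ u_j'$ is an immersion positively transverse to $X$. Let $S_j$ be the compact oriented surface, mapped to $Y$ by $\pi$, obtained by gluing $u_j'$ to $C_j\cap\{\tau\le t_1\}$.

No component of $C_j\cap\{\tau\le t_1\}$ is vertical, as each one reaches level $t_1$, where $h>0$. So $S_j$ is positively transverse to $X$ away from finitely many points. The boundary of $S_j$ does not depend on $j$. By (D3) and (D4), the integral cycles $S_j-S_1$ have bounded periods, so they represent finitely many classes in $H_2(Y;\R)$. Passing to a subsequence and renumbering, we may assume that $S_j-S_1$ is zero in $H_2(Y;\R)$ for all $j$.

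\smallskip
\emph{Step 3: the upper bound.}
Choose a point $y$ that lies on none of the $S_j$, and whose orbit avoids their common boundary and all their non-transverse points. Almost every point has these properties. Let $n_j(s)$ be the number of pairs $(x,s')\in S_j\times[0,s]$ with $\pi(x)=\phi^{s'}(y)$. All these crossings are positive.

By minimality there are times $s_k\to\infty$ with $\phi^{s_k}(y)\to y$. Fix $j$. For large $k$ we can close the orbit segment $\phi^{[0,s_k]}(y)$ by a short arc that misses $S_j$ and $S_1$. The resulting loop has intersection number zero with $S_j-S_1$. Thus
\begin{equation}\label{eq: count}
n_j(s_k)=n_1(s_k)\qquad\text{for large }k.
\end{equation}
Every point of $S_1$ has a neighborhood that is crossed a bounded number of times by any short orbit segment. This is clear at a transverse point. At a zero of $h$, it follows from positivity of intersections with the nearby vertical discs. By compactness, $n_1(s)\le c_1(s+1)$ for some constant $c_1$.

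\smallskip
\emph{Step 4: the lower bound.}
Fix $\epsilon$. The plaque at a point $x\in P_\epsilon(C_j)$ has slope at least $\epsilon$ at its center. By the compactness of plaques, there is $r(\epsilon)>0$ such that every orbit passing within distance $r(\epsilon)$ of $\pi(x)$ crosses the projection of the plaque less than one time unit before or after. By minimality, all sufficiently long orbit segments are $r(\epsilon)$-dense. So there is $s(\epsilon)$, independent of $x$ and $j$, such that every orbit segment of duration $s(\epsilon)$ crosses the projection of the plaque.

Take a maximal $\epsilon/5$-separated family in $P_\epsilon(C_j)$, and let $N$ be its cardinality. The corresponding plaques are disjoint in $C_j$ and lie below level $t_1$. Hence $\liminf n_j(s)/s\ge N/s(\epsilon)$. With \eqref{eq: count} we get $N\le c_1s(\epsilon)$, and so $|P_\epsilon(C_j)|\le c\,c_1\epsilon^2s(\epsilon)$.
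\end{proof}

From now on we work with the subsequence given by Lemma~\ref{lemma: flux}.

\subsection{Transverse plaques far down}

Stokes' theorem forces a curve that is bounded below to have a large slope on average near its bottom. We turn this into a plaque of definite size.

\begin{lemma}\label{lemma: transverse}
There are $\epsilon_1>0$ and, for large $j$, points $x_j\in P_{\epsilon_1}(C_j)$ with $\tau(x_j)\to-\infty$.
\end{lemma}

\begin{proof}
Fix a function $\chi(\tau)$ that equals $1$ for $\tau\le-8$ and $0$ for $\tau\ge-7$. Let $w=e^{-\Lambda\tau}$, with $\Lambda$ to be chosen. The form $\chi w\mu$ has compact support on $C_j$, so $\int_{C_j}d(\chi w\mu)=0$. By \eqref{eq: basic} and (D3),
\[
\Lambda\int_{C_j^-}w\,(1-h^2)\,dA\le c\int_{C_j^-}w\,dA+O(1),
\]
where $c$ does not depend on $\Lambda$, and $O(1)$ is bounded in $j$. Fix $\Lambda=2c$. Then
\[
\int_{C_j^-}w\,h^2\,dA\ge\frac12\int_{C_j^-}w\,dA-O(1).
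\]
On the other hand, multiply \eqref{eq: slope} by $w(t)$ and sum over the integers $t\le-8$. This gives
\[
\int_{C_j^-}w\,h^2\,dA\le c'\epsilon^2\int_{C_j^-}w\,dA+c'\int_{P_\epsilon(C_j)}w\,dA+O(1),
\]
with $c'$ independent of $\epsilon$ and $j$. Choose $\epsilon_1\le\rho_0$ with $c'\epsilon_1^2\le1/4$. We obtain
\[
c'\int_{P_{\epsilon_1}(C_j)}w\,dA\ge\frac14\int_{C_j^-}w\,dA-O(1).
\]
The right-hand side tends to infinity, by \eqref{eq: lower} and (D2). Since $|P_{\epsilon_1}(C_j)|$ is bounded, the supremum of $w$ on $P_{\epsilon_1}(C_j)$ tends to infinity.
\end{proof}

\subsection{Vertical plaques everywhere}

We next look, at a given low level, at a curve that goes much further down.

\begin{lemma}\label{lemma: vertical}
Let $t_i\to-\infty$ with $t_i\ge\beta_i$. After passing to a subsequence in $i$, there are indices $j(i)$ with $\beta_{j(i)}<\beta_i$ that have the following property. Let $C_i'$ be the translate of $C_{j(i)}$ by $-t_i$. Then every $z\in\R\times Y$ is the limit of $\rho_0$-regular points $z_i\in C_i'$ whose plaques converge smoothly to a vertical disc.
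\end{lemma}

\begin{proof}
\emph{Step 1: the mean slope tends to zero.}
Put $w_i=e^{-|\tau-t_i|}$. For each large integer $k$, the images under $\tau$ of the area measures of $P_{1/k}(C_j)$ have bounded mass, by Lemma~\ref{lemma: flux}. Along a subsequence of indices $j$, they converge vaguely, for every $k$, to a finite measure $p_k$ on $\R$. We have $\int w_i\,dp_k\to0$ as $i\to\infty$. By a diagonal argument we can choose $j(i)$ so that $\beta_{j(i)}<\beta_i$ and
\[
\int_{P_{1/k}(C_{j(i)})}w_i\,dA\longrightarrow0\qquad\text{for every }k.
\]
Put $a_i=\int_{C_{j(i)}^-}w_i\,dA$. By \eqref{eq: lower}, $a_i$ is bounded away from zero. Multiply \eqref{eq: slope}, for $\epsilon=1/k$, by $w_i(t)$ and sum over the integers $t\le-8$. By (D3), the part of the curve above level $-8$ contributes $o(1)$. The integral of $w_ih^2$ over $C_{j(i)}^-$ is therefore at most $ck^{-2}a_i+o(1)$. As $k$ is arbitrary,
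\begin{equation}\label{eq: smallslope}
\int_{C_{j(i)}^-}w_i\,h^2\,dA=o(a_i),\qquad\text{hence}\qquad\int_{C_{j(i)}^-}w_i\,h\,dA=o(a_i).
\end{equation}

\smallskip
\emph{Step 2: the limit measure has full support.}
The area of $C_i'$ in any fixed slab is $O(a_i)$. Passing to a subsequence, the area measures of $C_i'$, divided by $a_i$, converge vaguely to a measure $m$ on $\R\times Y$.

We first check that $m\neq0$. Let $u$ be a smooth function on $\R$ with $u(s)=-\operatorname{sign}(s)e^{-|s|}$ for $|s|\ge1$, so that $u'(s)=e^{-|s|}$ there. Apply Stokes' theorem on $C_{j(i)}$ to $\chi(\tau)u(\tau-t_i)\mu$, with $\chi$ as in the previous proof. By \eqref{eq: basic} and \eqref{eq: smallslope},
\[
\int_{C_{j(i)}^-}u'(\tau-t_i)\,dA=o(a_i).
\]
It follows that $a_i\le c\,|C_{j(i)}[t_i,1]|+o(a_i)$. So $m([-1,1]\times Y)>0$.

Now let $F$ be a smooth function with compact support in $\R\times Y$. Along a curve,
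\[
d(F\,d\tau)=\big(-X\cdot F+O(h)\big)dA,\qquad d(F\mu)=\big(\partial_\tau F+O(h)\big)dA .
\]
Both forms have zero integral over $C_i'$. By \eqref{eq: smallslope} we get $\int X\cdot F\,dm=\int\partial_\tau F\,dm=0$. So $m$ is invariant under the flow and under translations. By minimality, its support is all of $\R\times Y$.

\smallskip
\emph{Step 3: the mean curvature defect $K^-$ tends to zero.}
Fix a function $\psi(\tau)\ge0$ with compact support. All the integrals below are taken over $C_i'$. By \eqref{eq: total}, the integral of $(1+|\II|)^2$ over a fixed slab is $O(a_i)$. Lemma~\ref{lemma: GB}, the Cauchy--Schwarz inequality and \eqref{eq: smallslope} give
\[
\Big|\int\psi K\Big|\le\frac{c_\psi}{\ell}\,a_i+o(a_i)
\]
for every $\ell$, where $c_\psi$ depends only on $\psi$. Thus $\int\psi K=o(a_i)$.

To treat $K^+$ we use the following observation.
\begin{itemize}
\item[($*$)] For fixed $\rho$ and $\eta>0$, the $\rho$-regular points of $C_i'$ in a fixed slab whose plaque satisfies $\int h^2\ge\eta$ form a set of area $o(a_i)$.
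\end{itemize}
Indeed, a maximal $\rho/5$-separated family of such points has disjoint plaques. By \eqref{eq: smallslope} it has $o(a_i)$ elements, and the discs of radius $\rho/5$ around them cover the set.

Fix $\rho$ and $\delta>0$. Vertical curves are flat. So, by the compactness of plaques, there is $\eta>0$ such that $\int h^2\ge\eta$ on the plaque at any $\rho$-regular point where $K\ge\delta$. By ($*$) these points have area $o(a_i)$. The points in the support of $\psi$ that are not $\rho$-regular have area at most $c_\psi\rho^2a_i$, by Lemma~\ref{lemma: regular}(b) and \eqref{eq: total}. Since $K\le c$, we find
\[
\int\psi K^+\le c_\psi(\rho^2+\delta)\,a_i+o(a_i).
\]
As $\rho$ and $\delta$ are arbitrary, $\int\psi K^+=o(a_i)$. Therefore $\int\psi K^-=o(a_i)$.

\smallskip
\emph{Step 4: conclusion.}
By Step 3 and Lemma~\ref{lemma: regular}(b), the points of $C_i'$ in a fixed slab that are not $\rho_0$-regular have area $o(a_i)$. Let $O$ be a relatively compact neighborhood of $z$, and let $\eta>0$. By Step 2, $\liminf|C_i'\cap O|/a_i>0$. So by ($*$), for large $i$, the set $O$ contains a $\rho_0$-regular point of $C_i'$ whose plaque satisfies $\int h^2<\eta$. Let $O$ shrink to $z$ and $\eta$ tend to $0$. We obtain $\rho_0$-regular points $z_i\to z$ such that every limit of their plaques is vertical, and hence is the vertical disc centered at $z$.
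\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm: none}]
Let $x_i\in P_{\epsilon_1}(C_i)$ be given by Lemma~\ref{lemma: transverse}, and put $t_i=\tau(x_i)$. After translation by $-t_i$, a subsequence of the plaques at $x_i$ converges smoothly to a holomorphic disc $D$ with slope at least $\epsilon_1$ at its center. Choose two distinct interior points $z$ and $z'$ of $D$ at which the slope is positive.

Apply Lemma~\ref{lemma: vertical} to the levels $t_i$. The translates of $C_{j(i)}$ by $-t_i$ contain plaques that converge to the vertical discs centered at $z$ and at $z'$. Two distinct complex lines in a complex plane are transverse, so these discs meet $D$ transversely at $z$ and at $z'$. Transverse intersections persist. Hence, for large $i$, the curves $C_i$ and $C_{j(i)}$ meet in at least two points. Since $\beta_{j(i)}<\beta_i$, we have $j(i)\neq i$. This contradicts (D5).
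\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Vector fields transverse to a contact structure}

Theorem~\ref{thm: sphere} follows at once from Proposition~\ref{prop: exist} and Theorem~\ref{thm: none}.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We first note that the lift of $X$ to a connected finite regular cover is minimal. Indeed, a minimal set of the lift projects onto $Y$. Its images under the deck transformations are minimal sets, so they are equal or disjoint, and they fill the cover. By connectedness there is only one of them.

By Proposition~\ref{prop: exist} and Theorem~\ref{thm: none}, we conclude that $\pi_2(Y)=0$, that $\xi$ is tight on every finite cover, and that no finite cover is $\Sp^3$. By the Poincar\'e conjecture, proved by Perelman, $\pi_1(Y)$ is infinite. Hence $Y$ is aspherical.

The group $\pi_1(Y)$ is residually finite, by geometrization and \cite{Hem}. An overtwisted disc in the universal cover would therefore embed in some finite cover. So $\xi$ is universally tight.
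\end{proof}

\subsection{Vector fields tangent to a contact structure}\label{ssec: tangent}

Suppose that $X$ vanishes nowhere and that $\alpha(X)\ge0$ for a contact form $\alpha$. If $\mu$ is a $1$-form with $\mu(X)=1$, then $\alpha+\epsilon\mu$ is a contact form for small $\epsilon>0$, and it is positive on $X$. So $X$ is transverse to a contact structure. This applies to horocycle flows, which are tangent to the canonical contact structure of the unit tangent bundle.

\begin{proof}[Proof of Corollary~\ref{cor: tangent}]
A minimal vector field vanishes nowhere, so the first assertion follows from the remark above and Theorem~\ref{thm: main}. Every contact structure on $\Sp^3$ is the kernel of a contact form. The form dual to the Hopf vector field in the round metric is a contact form. This gives the two special cases.
\end{proof}

\subsection{The Ruelle invariant}\label{ssec: ruelle}

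Let $X$ be a nowhere vanishing vector field on $\Sp^3$. The normal bundle $T\Sp^3/\R X$ is trivial; fix a trivialization. The linearized flow acts on normal directions, and this action lifts to a flow
\[
\Phi^t(y,\theta)=\big(\phi^t(y),\theta+\Theta_t(y,\theta)\big)
\]
on $\Sp^3\times\R$. For fixed $t$ and $y$, the function $\Theta_t(y,\cdot)$ oscillates by less than $\pi$. The \emph{Ruelle invariant} of an invariant probability measure $\nu$ is
\[
\Ru(\nu)=\lim_{t\to\infty}\frac1t\int\Theta_t(y,0)\,d\nu(y).
\]
It is an affine function of $\nu$. It equals $\int\partial_t\Theta_t|_{t=0}\,d\hat\nu$ for every invariant probability measure $\hat\nu$ on $\Sp^3\times\R/2\pi\mathbb{Z}$ that projects to $\nu$.

The next lemma is an averaging argument of the kind introduced by Schwartzman \cite{Sch}.

\begin{lemma}\label{lemma: ruelle}
If $\Ru(\nu)\ne0$ for every invariant probability measure $\nu$, then $X$ is tangent to a contact structure.
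\end{lemma}

\begin{proof}
By convexity $\Ru$ has constant sign, say positive. We claim that $\Theta_s>0$ everywhere for some $s>0$. Otherwise there are arbitrarily long orbit segments of $\Phi$ along which the angle does not increase overall. Their empirical measures accumulate on an invariant measure $\hat\nu$ whose projection $\nu$ has $\Ru(\nu)\le0$.

Now set
\[
F(y,\theta)=\theta+\frac1s\int_0^s\Theta_t(y,\theta)\,dt .
\]
We have $\partial_\theta F>0$ and $F(y,\theta+2\pi)=F(y,\theta)+2\pi$. The derivative of $F$ along $\Phi$ is $\Theta_s/s>0$. So $\{F=0\}$ is the graph of a smooth function on $\Sp^3$, and this graph is transverse to $\Phi$. Let $V$ be a vector field whose normal direction is given by this function. Transversality means that $[X,V]$ is nowhere in the plane spanned by $X$ and $V$. This plane field is thus a contact structure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: ruelle}]
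The first assertion follows from Lemma~\ref{lemma: ruelle} and Corollary~\ref{cor: tangent}. If $X$ is uniquely ergodic and preserves a volume, then its only invariant probability measure has full support. So $X$ is minimal, and the second assertion follows from the first.
\end{proof}

\end{document}
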